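# Complete intersection modifications, absolute purity, and integral arithmetic intersection theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every integral separated scheme of finite type over a field or over $\mathbb Z$ has a projective birational modification that is a local complete intersection. From this we construct intersection products with integer coefficients on the Chow groups and arithmetic Chow groups of regular arithmetic schemes. We then prove the absolute purity conjecture for algebraic cobordism and for integral motivic cohomology. This gives integral products and pullbacks for higher Chow groups and higher arithmetic Chow groups over rings of integers.

## 1. Introduction

Burgos Gil and Goswami [BG] develop higher arithmetic intersection theory over a field and ask for such a theory over arithmetic rings. The obstacle already appears for ordinary cycles. If $X$ is regular but not smooth over $\mathbb Z$, then neither the moving lemma nor reduction to the diagonal is available.

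### Previous results

- Gillet and Soulé constructed products on $\mathrm{CH}^*(X)\otimes\mathbb Q$ and $\widehat{\mathrm{CH}}{}^*(X)\otimes\mathbb Q$ [GS1, GS2]. Alterations also give rational products [We]. Integral products were known for schemes smooth over a Dedekind base. For the general integral problem, and the related multiplicativity of the codimension filtration on $K_0$, see [Fu, Ch. 20] and [Gi].
- Holmstrom and Scholbach constructed a higher theory over arithmetic rings from rational motivic cohomology [HS]. Taylor showed that integral higher Chow groups form a module over motivic cohomology [Ta].
- Déglise conjectured absolute purity for $\mathrm{MGL}$ and $\mathrm{H}\mathbb Z$ [De]. Absolute purity is known for étale cohomology (Gabber), for $K$-theory, with rational coefficients, and in equal characteristic [CD, DFJK]. For $\mathrm H\mathbb Z$ in mixed characteristic it is known at closed points of Dedekind schemes [Sp]; see also [Ta, Rö].
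- Resolution of singularities in mixed characteristic is known up to dimension three (Cossart–Piltant). In all dimensions, Cohen–Macaulay modifications exist [Ka, Če].

### New results

Let $A$ be a principal ideal domain, possibly a field. All $A$-schemes are separated and of finite type.

**Theorem A.** *Every integral $A$-scheme $X$ admits a projective birational morphism $Y\to X$ such that $Y$ is integral and quasi-projective over $A$, and all local rings of $Y$ are complete intersections.*

**Theorem B.** *Let $X$ be a connected regular $A$-scheme and $Z\subset X$ a closed subset. Capping with $[X]$ identifies Fulton's bivariant group $A^p(Z\to X)$ with $\mathrm{CH}^p_Z(X)$. This gives commutative and associative products*
$$\mathrm{CH}^p_Z(X)\otimes \mathrm{CH}^q_W(X)\to \mathrm{CH}^{p+q}_{Z\cap W}(X),$$
*compatible with pullback along all morphisms of regular $A$-schemes. They give Serre's multiplicities on proper intersections, and they lift the rational products of Gillet and Soulé. Moreover*
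$$F^pK_0^Z(X)\cdot F^qK_0^W(X)\subset F^{p+q}K_0^{Z\cap W}(X).$$

**Theorem C.** *If $X$ is regular, flat and projective over $\mathbb Z$, the Gillet–Soulé product lifts to a commutative ring structure on $\widehat{\mathrm{CH}}{}^*(X)$.*

**Theorem D (absolute purity).** *Let $i:Z\to X$ be a closed immersion of codimension $c$ between regular Noetherian schemes of finite dimension. For $E=\mathrm{MGL}$, and for Spitzweck's spectrum $E=\mathrm H\mathbb Z$, the purity map $E_Z(-c)[-2c]\to i^!E_X$ is an equivalence.*

**Theorem E.** *For $X$ regular and quasi-projective over $\mathbb Z$, the Bloch–Levine higher Chow groups satisfy*
$$\mathrm{CH}^p(X,n)\cong H^{2p-n}(X,\mathbb Z(p)).$$
*They therefore form a graded-commutative ring, contravariant for all morphisms of such schemes. There are contravariant graded-commutative nonunital rings $\widehat{\mathrm{CH}}{}^*(X,*)^0$ with exact sequences*
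$$\cdots\to H_{\mathcal D}^{2p-n-1}(X_{\mathbb R},\mathbb R(p))\to\widehat{\mathrm{CH}}{}^p(X,n)^0\to \mathrm{CH}^p(X,n)\to H_{\mathcal D}^{2p-n}(X_{\mathbb R},\mathbb R(p))\to\cdots .$$

The last groups are higher arithmetic Chow groups of the type introduced over fields by Goncharov and by Burgos Gil–Feliu (see [BG, §7]). I do not construct the larger Takeda-type groups for $n>0$, and I do not treat purity for the sphere spectrum. The modification in Theorem A need not be normal, nor an isomorphism over the regular locus.

The proof of Theorem A combines Tevelev's tropical compactifications [Te] with the polynomial expansions used in MacLane's theory of key polynomials. It is in the spirit of Teissier's toric approach to resolution. The passage from modifications to products follows the bivariant method used with alterations in [We]. The use of traces to prove purity goes back to Gabber.

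## 2. Proof of Theorem A

Replace $A$ by its image in the function field $K$ of $X$. For a Laurent polynomial $E=\sum a_mY^m\in A[Y_1^{\pm1},\dots,Y_N^{\pm1}]$ and $w\in\mathbb R^N$, let $\mathrm{in}_wE$ be the sum of the nonzero terms for which $\langle w,m\rangle$ is minimal.

A *presentation* in $K$ consists of elements $y_1,\dots,y_N\in K^\times$, an integer $c$, and a finite set of *systems* $(E_1,\dots,E_c)$ of Laurent polynomials, subject to two conditions.

1. Each system generates the kernel of $A[Y^{\pm1}]\to K$, $Y_i\mapsto y_i$.
2. For every $w\in\mathbb R^N$, there is a system for which $V(\mathrm{in}_wE_1,\dots,\mathrm{in}_wE_c)\subset\mathbb G_{m,A}^N$ is empty or has codimension at least $c$.

The system in (2) may depend on $w$. Call an element of $K$ *monomial* if it is a unit of $A$ times a Laurent monomial in the $y_i$.

**Proposition 2.1.** *Let $K$ be a finitely generated extension of $\operatorname{Frac}A$ and $\Lambda\subset K^\times$ a finite set. There is a presentation in which every element of $\Lambda$ is monomial.*

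*Proof.* Suppose first that $K=\operatorname{Frac}A$. Let $p_1,\dots,p_N$ be the pairwise non-associated primes occurring in $\Lambda$. Take $y_i=p_i$ and the single system $(Y_i-p_i)$. The initial form of $Y_i-p_i$ is $Y_i$, $Y_i-p_i$ or $-p_i$, according as $w_i$ is negative, zero or positive. If one weight is negative, or two are positive, the zero locus is empty. Otherwise it is empty or has codimension $N$.

By induction, we may now suppose that $K=F(x)\neq F$ and that the result holds for $F$. If $x$ is algebraic over $F$, let $M$ be its minimal polynomial.

*Step 1: a finite set of polynomials.* Write each element of $\Lambda$ as an element of $F^\times$ times a quotient of monic polynomials in $x$. In the algebraic case, take these of degree less than $\deg M$. Let $\mathcal P\subset F[T]$ consist of the nonconstant ones, together with $T$ and, in the algebraic case, $M$.

Close $\mathcal P$ under the following operation. Given $P,Q\in\mathcal P$ with $\deg Q\le\deg P$, write
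$$P=\sum_i a_iQ^i,\qquad \deg a_i<\deg Q,$$
and adjoin the monic scalar multiples of the nonconstant $a_i$. A new polynomial of degree $d$ arises only from two polynomials of degree greater than $d$. By descending induction on $d$, the closure is finite.

List it as $P_1=T,P_2,\dots,P_n$ in order of nondecreasing degree, and put $P_0=1$. In the algebraic case $P_n=M$, and all other degrees are smaller. For $1\le k<j\le n$ we have
$$P_j=\sum_i c_{jki}\,P_{r(j,k,i)}\,P_k^{\,i},\qquad c_{jki}\in F,\quad 0\le r(j,k,i)<k. \tag{2.1}$$

*Step 2: the systems.* Choose a presentation in $F$ in which the nonzero $c_{jki}$ and the scalars from Step 1 are monomial, and fix monomial expressions for them. Adjoin variables $Z_j\mapsto P_j(x)$ for $1\le j\le n$, except that in the algebraic case $Z_n$ denotes the constant $0$. Put $Z_0=1$ and
$$E_{jk}=Z_j-\sum_i c_{jki}\,Z_{r(j,k,i)}\,Z_k^{\,i}.$$
A new system is an old system together with $E_{2,k(2)},\dots,E_{n,k(n)}$, for any choice of indices $1\le k(j)<j$. All elements of $\Lambda$ are now monomial.

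Let $R=A[y^{\pm1}]\subset F$. By (2.1), each $P_j$ lies in $R[T]$. The quotient by any new system is $R[T][1/\prod_jP_j]$ in the transcendental case, and $(R[T]/M)[1/\prod_{j<n}P_j]$ in the algebraic case. Both rings embed in $K$, the second because $M$ is monic. This proves (1).

*Step 3: initial forms.* Fix $w$, and choose an old system satisfying (2) for the restriction of $w$. Put $k(2)=1$, and for $2\le j\le n$ put
$$k(j+1)=\begin{cases}k(j)&\text{if the variable }Z_j\text{ occurs in }\mathrm{in}_wE_{j,k(j)},\\ j&\text{otherwise.}\end{cases}$$
Fix a geometric point of the old torus. Each nonzero $c_{jki}$ takes a nonzero value there. Consider the solutions $(z_1,\dots,z_j)$ of the new initial equations with index at most $j$, where all variables take nonzero values. We claim that, with $k=k(j+1)$:

> The tuple $(z_1,\dots,z_{k-1})$ takes finitely many values, and $z_{k+1},\dots,z_j$ are determined by $z_1,\dots,z_k$.

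This is trivial for $j=1$. Assume it for $j-1$, and write $k=k(j)$. If $Z_j$ occurs in $\mathrm{in}_wE_{jk}$, then that equation determines $z_j$.

Otherwise the equation is a nonempty subsum of $\sum_i c_{jki}z_{r(j,k,i)}z_k^i$ set equal to zero. Its coefficients are nonzero and depend only on $z_1,\dots,z_{k-1}$. Hence $z_k$ takes finitely many values, and so does $(z_1,\dots,z_{j-1})$. This proves the claim.

Take $j=n$. In the transcendental case the solutions form a set of dimension at most one in $\mathbb G_m^n$. In the algebraic case $k(n+1)=n$, so they form a finite set in $\mathbb G_m^{n-1}$. In both cases they have codimension at least $n-1$ in the fibre. The dimension formula for the flat projection between the two tori gives (2). ∎

*Proof of Theorem A.* By Chow's lemma and passage to a closure, we may assume that $X$ is closed in $\mathbb P^r_A$. Apply Proposition 2.1 to the nonzero ratios of the homogeneous coordinates.

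Choose a smooth projective fan in $\mathbb R^N$ that refines the normal fans of the Newton polytopes of all equations in all systems. Require it also to refine the normal fan of the convex hull of the exponents of the coordinate ratios $x_i/x_0$, where $x_0\ne0$ on $X$. Let $B$ be the associated smooth projective toric $A$-scheme. Let $Y\subset B$ be the closure of the integral scheme $\operatorname{Spec}A[y^{\pm1}]\subset\mathbb G_{m,A}^N$. The monomial map to $\mathbb P^r_A$ extends to $B$, and it induces a projective birational morphism $Y\to X$.

Let $z\in Y$ lie in the orbit of a cone $\sigma$. Write the corresponding chart as $\operatorname{Spec}A[u_1,\dots,u_s,v^{\pm1}]$, so that the orbit is $V(u_1,\dots,u_s)$. Choose $w$ in the relative interior of $\sigma$ and a system satisfying (2) for $w$.

Divide each $E_a$ by a Laurent monomial $m_a$ occurring in its initial form. By the choice of the fan, $E_a'=E_a/m_a$ is regular on the chart. Its restriction to the orbit is $(\mathrm{in}_wE_a)/m_a\in A[v^{\pm1}]$. By (2), the elements
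$$E'_1,\dots,E'_c,u_1,\dots,u_s$$
generate an ideal of height $c+s$ in the regular local ring $\mathcal O_{B,z}$. They are therefore a regular sequence.

Thus $C=\mathcal O_{B,z}/(E'_1,\dots,E'_c)$ is a complete intersection, and it embeds in $C[1/u_1\cdots u_s]$. By (1), the $E'_a$ define $Y$ on the torus. It follows that $C=\mathcal O_{Y,z}$. ∎

## 3. Proof of Theorem B

We use Chow groups, refined Gysin maps and bivariant classes over a regular base [Fu, Chs. 6, 17 and §20.1].

Let $T\to X$ be a morphism with $T$ integral, and choose $q:Y\to T$ as in Theorem A. The composite $g:Y\to X$ factors through an immersion into the regular scheme $X\times\mathbb P^r$. This immersion is regular, because the local rings of $Y$ are complete intersections (EGA IV, 19.3.2). So $g$ is an lci morphism, and $g^![X]=[Y]$.

Bivariant classes commute with lci Gysin maps and with proper pushforward. Every $c\in A^p(Z\to X)$ therefore satisfies
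$$c\cap[T]=q_*g^!(c\cap[X]).$$
Hence $c\cap[X]$ determines $c$.

Conversely, let $T=V\subset Z$ be an integral closed subscheme. The operations $q_*g^!$ define a bivariant class $c_V$ with $c_V\cap[X]=[V]$. This proves the isomorphism.

Composition and pullback of bivariant classes now give associative products with supports and multiplicative pullbacks. The products are commutative because the generators $c_V$ commute with every bivariant class.

For the filtration, identify $K_0^Z(X)$ with $G_0(Z)$. The difference $[Rg_*\mathcal O_Y]-[\mathcal O_V]$ is supported on a proper closed subset of $V$. By induction on dimension, the classes $[Rg_*\mathcal O_Y]$ with $V\subset Z$ and $\operatorname{codim}V\ge p$ generate $F^pK_0^Z(X)$. For an integral closed subscheme $V'\subset W$, the projection formula gives
$$[Rg_*\mathcal O_Y]\cdot[\mathcal O_{V'}]=g_*[Lg^*\mathcal O_{V'}].$$

Pullback in $G_0$ along an lci morphism shifts the dimension filtration by the virtual relative dimension, and it agrees with the Chow Gysin map on graded pieces. Indeed, deformation to the normal cone reduces this to the zero section of a vector bundle, where both maps invert flat pullback.

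So the filtration is multiplicative, and $\mathrm{CH}^*_Z(X)\to\operatorname{gr}^*K_0^Z(X)$ respects products. At the generic points of a proper intersection this is Serre's Tor formula. After tensoring with $\mathbb Q$, the map is the isomorphism by which [GS1] defines its product. ∎

## 4. Proof of Theorem C

We follow the construction of [GS2], using Theorem B for the cycles. Let $\hat Y=(Y,g_Y)$ and $\hat Z=(Z,g_Z)$ be arithmetic cycles that meet properly on $X_{\mathbb Q}$. Put
$$\beta(\hat Y,\hat Z)=[(Y\cdot Z,\;g_Y*g_Z)]\in\widehat{\mathrm{CH}}{}^*(X).$$
The cycle $Y\cdot Z$ is defined up to rational equivalence inside $|Y|\cap|Z|$. By dimension, such equivalences take place in closed fibres over $\mathbb Z$. So $\beta$ is well defined. It is biadditive, symmetric, and associative on cycles in general position, because the $*$-product has these properties [GS2, §2.2].

Let $z$ be the coordinate on $\mathbb P^1$ and $\square=\mathbb P^1\setminus\{1\}$. Arithmetic rational equivalence is generated by the elements
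$$\partial\Gamma=\bigl(\Gamma_0-\Gamma_\infty,\;-\mathrm{pr}_*(\log|z|^2\,\delta_\Gamma)\bigr),$$
where $\Gamma\subset X\times\mathbb P^1$ is integral and not contained in $X\times\{0,\infty\}$. This follows by taking graphs and norms, as in [BG, Prop. 7.3]. Say that $\Gamma$ is *transverse* to $Z$ if, over $\mathbb Q$, it meets $|Z|\times\square$, $|Z|\times0$ and $|Z|\times\infty$ properly.

**Lemma 4.1.** *If $\Gamma$ is transverse to $Z$, then $\beta(\partial\Gamma,\hat Z)=0$.*

*Proof.* Let $\Gamma'$ be a cycle on $\Gamma\cap(|Z|\times\mathbb P^1)$ representing $c_Z\cap[\Gamma]$. Since $c_Z$ is bivariant, we have, with supports,
$$(\Gamma_0-\Gamma_\infty)\cdot Z=0^!\Gamma'-\infty^!\Gamma'.$$
Components of $\Gamma'$ lying over a closed point of $\operatorname{Spec}\mathbb Z$ contribute cycles that are rationally trivial in that fibre. Components in $X\times\{1\}$ contribute nothing. The remaining part $\Gamma''$ is the closure of the proper intersection $\Gamma_{\mathbb Q}\cdot(Z_{\mathbb Q}\times\square)$.

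On $X(\mathbb C)$, modulo $\operatorname{im}\partial+\operatorname{im}\bar\partial$, one has
$$\mathrm{pr}_*(\log|z|^2\delta_\Gamma)*g_Z=\mathrm{pr}_*(\log|z|^2\delta_{\Gamma''})$$
by [GS2, §4.2.5] or [BG, Lemma 7.13]. Hence $\beta(\partial\Gamma,\hat Z)=[\partial\Gamma'']=0$. ∎

Suppose that $\hat Y=\sum\pm\partial\Gamma_a$ meets $Z$ properly over $\mathbb Q$. Apply the moving lemma on the smooth variety $X_{\mathbb Q}$ [BG, §3.2] and take closures. It changes $\hat Z$, by boundaries transverse to $Y$, into a cycle $\hat Z'$ that meets $Y$ properly over $\mathbb Q$ and is transverse to every $\Gamma_a$. Two applications of Lemma 4.1 give
$$\beta(\hat Y,\hat Z)=\beta(\hat Y,\hat Z')=0.$$

Any two classes have representatives meeting properly over $\mathbb Q$. Given two such pairs $(\hat Y_1,\hat Z_1)$ and $(\hat Y_2,\hat Z_2)$, choose a representative $\hat Z_3$ of the second class meeting both $Y_1$ and $Y_2$ properly over $\mathbb Q$. Then
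$$\beta(\hat Y_1,\hat Z_1)=\beta(\hat Y_1,\hat Z_3)=\beta(\hat Y_2,\hat Z_3)=\beta(\hat Y_2,\hat Z_2).$$
So $\beta$ defines a ring structure. By Theorem B it lifts that of [GS2]. ∎

## 5. Absolute purity for MGL

### 5.1. Standard facts

For $E\in\mathrm{SH}(X)$ and an $X$-scheme $T$, let $E(T)$ be the mapping spectrum from $\mathbf 1_T$ to $E_T$. For a presheaf of spectra $F$ and a closed subscheme $D\subset T$, put $F(T,D)=\operatorname{fib}(F(T)\to F(D))$. We use the following results.

- **(F1)** $\mathrm{SH}$ satisfies localization, smooth and proper base change, the projection formula, continuity, and homotopy purity for smooth pairs. On Noetherian schemes of finite dimension, equivalences are detected on residue fields [CD].
- **(F2)** The presheaf $T\mapsto E(T)$ is a cdh sheaf [Ci].
- **(F3)** Smoothable lci morphisms have fundamental classes, compatible with composition and Tor-independent base change. These define the purity maps. For a projective lci morphism $\pi:Y\to P$ of virtual dimension zero, they give an $\mathrm{MGL}$-linear trace $\pi_*\mathrm{MGL}_Y\to\mathrm{MGL}_P$ [DJK].
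- **(F4)** For every field $k$, one has $\mathrm{MGL}^{0,0}(k)=\mathbb Z$ (Morel; see [Ho, §3]).
- **(F5)** Henselian valuation rings are points of the cdh topology. Their localizations at primes and their quotients by primes are again henselian valuation rings [EHIK].

A *modification* is a proper birational morphism of integral schemes. Theorem A enters only through the following lemma.

**Lemma 5.1.** *Let $P$ be regular, integral, separated and of finite type over $\mathbb Z$, and let $\pi:Y\to P$ be a modification. Then $\mathrm{MGL}_P\to\pi_*\mathrm{MGL}_Y$ has a retraction.*

*Proof.* By Theorem A we may replace $Y$ by a further modification, so that $\pi$ is projective and lci. The composite of the unit and the trace is multiplication by a class $u\in\mathrm{MGL}^{0,0}(P)$, which is a unit at the generic point.

By (F4), the value of $u$ at each point is an integer. This integer is the rank of the image of $u$ in $\mathrm{KGL}^{0,0}(P)=K_0(P)$, so it is constant. Hence $u$ is invertible by (F1). ∎

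### 5.2. Reformulation

Let $S=\operatorname{Spec}\mathbb Z[t]$. Write $j$ for any inclusion of the locus where $t$ is invertible. Put $L=j_*\mathbf 1\in\mathrm{SH}(S)$, and use the same letter for its pullbacks. For a presheaf $F$ and an $S$-scheme $T$, put
$$F_t(T)=\operatorname{fib}\bigl(F(T)\to F(T[1/t])\bigr).$$
Call an $S$-scheme $X$ *admissible* if it is regular Noetherian of finite dimension and $Z=V(t)$ is a regular Cartier divisor, possibly empty.

For admissible $X$ and $E\in\mathrm{SH}(X)$, pull back the localization triangle on $S$, tensor with $E$, and apply $i^!$. This gives a triangle
$$i^*E(-1)[-2]\to i^!E\to i^!(E\otimes L). \tag{5.1}$$
By (F3), the first arrow is the purity map. Smooth schemes of finite type over $X$ are again admissible. Also, every closed immersion of regular schemes is locally a composite of such divisors. So Theorem D for $\mathrm{MGL}$ follows from the next statement.

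**Proposition 5.2.** *If $X$ is admissible and $E=\mathrm{MGL}(q)[2q]$, then $(E\otimes L)_t(X)=0$.*

It suffices to prove this for $X$ integral, separated and of finite type over $\mathbb Z$. Indeed, Zariski descent and continuity reduce the general case to a regular local ring $R$ with $t\in\mathfrak m\setminus\mathfrak m^2$. By [Po], $R$ is a filtered colimit of regular local rings $R_\alpha$ essentially of finite type over $\mathbb Z$. We may take the maps to be local and assume that $t$ comes from each $R_\alpha$. Then $t$ is a regular parameter of $R_\alpha$, and we conclude by spreading out and continuity.

### 5.3. Models of the cube

Let $\partial\subset\mathbb A^n$ be the divisor $\prod s_i(s_i-1)=0$. A *model* $(Q,D)$ consists of a proper morphism $b:Q\to S\times\mathbb A^n$ that is an isomorphism over $S[1/t]$, and a closed subscheme $D\subset Q$ that agrees with $\partial$ over $S[1/t]$. A morphism $(Q',D')\to(Q,D)$ is a map over $S\times\mathbb A^n$ sending $D'$ into $D$. A subscript $X$ denotes base change along $X\to S$.

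Put $G(Q,D)=b_*a_!\mathbf 1$, where $a:Q\setminus D\to Q$ is the inclusion, and put $G_0=G(S\times\mathbb A^n,S\times\partial)$. The object $G_0$ is a finite limit of direct images of units from the faces of the cube. These faces are smooth over $S$, so $j_*j^*G_0\simeq G_0\otimes L$. Adjunction therefore gives a map
$$\rho:G(Q,D)\to G_0\otimes L.$$
By proper base change and $\mathbb A^1$-invariance, it induces
$$\rho:E(Q_X,D_X)\to(E\otimes L)(X\times\mathbb A^n,X\times\partial)\simeq(E\otimes L)(X)[-n]. \tag{5.2}$$
This map is natural in $X$ and in the model.

Let $Q_1$ be the blow-up of $S\times\mathbb A^1$ along $t=s_1=0$, and let $\Delta_1$ be the strict transform of $S\times\partial$. The *standard model* is
$$Q_n=Q_1\times\mathbb A^{n-1},\qquad \Delta_n=(\Delta_1\times\mathbb A^{n-1})\cup(Q_1\times\partial).$$

**Lemma 5.3.** *For the standard model, (5.2) is an equivalence for every $S$-scheme $X$. Consequently, for every morphism of models $(Q',D')\to(Q_n,\Delta_n)$, the map*
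$$E_t(Q_{n,X},\Delta_{n,X})\to E_t(Q'_X,D'_X)$$
*has a retraction.*

*Proof.* By $\mathbb A^1$-invariance we may take $n=1$. Let $\mathrm{pr}:S\times\mathbb A^1\to S$ be the projection. Both $G(Q_1,\Delta_1)$ and $G_0\otimes L$ are finite extensions of objects pulled back from $S$ and objects supported on the sections $s_1=0,1$. On such objects, $\mathrm{pr}_*$ commutes with arbitrary base change and with tensoring by $E$. So it suffices to show that $\mathrm{pr}_*\rho$ is an equivalence in $\mathrm{SH}(S)$.

We may thus assume that $X$ is smooth over $S$ and that $E$ is a twist of the sphere. Then $\rho$ is restriction to the locus where $t$ is invertible. We must show that
$$\Delta_{1,X}/\Delta_{1,X}[1/t]\to Q_{1,X}/Q_{1,X}[1/t]$$
is a stable motivic equivalence over $\mathbb Z$.

All these schemes are smooth over $\mathbb Z$. The locus $t=0$ in $Q_{1,X}$ has two smooth strata. One is the strict transform $Z\times\mathbb A^1$. The other is the rest of the exceptional divisor, which is also an affine line over $Z$. One component of $\Delta_{1,X}$ meets only the first stratum, and the other meets only the second. Each intersection is transverse and is a section of the affine line. Homotopy purity and $\mathbb A^1$-invariance, applied to each stratum, prove the claim.

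For the second assertion, use (5.2) for $(Q',D')$, over both $X$ and $X[1/t]$. ∎

### 5.4. Representing a class

Let $\mathcal V$ be the tautological bundle of rank $r$ on a finite Grassmannian over $\mathbb Z$. Put $W=\mathbb P(\mathcal V\oplus\mathcal O)$ and $W'=\mathbb P(\mathcal V)$. On schemes of finite type over $\mathbb Z$, consider the presheaf of ordinary spectra
$$h^{\mathrm{pre}}(T)=\operatorname{cofib}\bigl(\Sigma^\infty_+W'(T)\to\Sigma^\infty_+W(T)\bigr).$$
Let $h$ be its cdh sheafification, extended to all rings by filtered colimits. We call $h$ a *Thom sheaf* of rank $r$. By (F2), the Thom class gives a map $h\to\mathrm{MGL}(r)[2r]$.

Let $V$ be a henselian valuation ring and $0\ne t\in V$. By (F5), $h$ and $h^{\mathrm{pre}}$ agree on $V$ and on $V[1/t]$. The valuative criterion for the proper schemes $W$ and $W'$ then gives
$$h_t(V)=0. \tag{5.3}$$

**Lemma 5.4.** *Let $\lambda\in\pi_*E_t(Q_{1,X},\Delta_{1,X})$. For a suitable $m$, replace $X$ by $X\times(\mathbb P^1)^m$, replace $q$ by $q+m$, and replace $\lambda$ by its $m$-fold $\mathbb P^1$-suspension. Then there are a Thom sheaf $h$ of rank $q$ and an integer $n$ such that the image of $\lambda$ under*
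$$E_t(Q_{1,X},\Delta_{1,X})\simeq E_t(Q_{n,X},\Delta_{n,X})[n-1]$$
*comes from $h_t(Q_{n,X},\Delta_{n,X})[n-1]$.*

*Proof.* The spectrum $\mathrm{MGL}$ is the $\mathbb P^1$-spectrum built from the Thom spaces $W/W'$. Hence, naturally in $T$,
$$E(T)\simeq\operatorname{colim}\,(L_{\mathrm{mot}}h^{\mathrm{pre}})\bigl(T_+\wedge(\mathbb P^1)^{\wedge m}\bigr).$$
The filtered colimit is over $m$ and over Grassmannians with $r=q+m$. Here $L_{\mathrm{mot}}$ is localization for the Nisnevich topology and $\mathbb A^1$; it commutes with restriction to smooth $T$-schemes.

The spectrum $E_t(Q_{1,X},\Delta_{1,X})$ is the total fibre of a square of values of $E$, and total fibres commute with filtered colimits. So after the stated replacement, $\lambda$ comes from $L_{\mathrm{mot}}h^{\mathrm{pre}}$.

We now use a version of the Karoubi–Villamayor construction. For a presheaf $F$, put
$$\Phi F(T)=\operatorname{cofib}\bigl((i_0^*,i_1^*):F(T\times\mathbb A^1)\to F(T)\oplus F(T)\bigr).$$
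Inclusion of the first summand gives a map $F\to\Phi F$, which is an equivalence if $F$ is $\mathbb A^1$-invariant. Inclusion of the second summand gives the negative of this map, since the diagonal factors through $F(T\times\mathbb A^1)$. It follows that $i_0^*$ and $i_1^*$ become homotopic in $\Phi F$.

They therefore agree on the homotopy presheaves of $\Phi^\infty F=\operatorname{colim}\Phi^kF$. By the multiplication homotopy on $\mathbb A^1$, the presheaf $\Phi^\infty F$ is $\mathbb A^1$-invariant.

Both $\Phi$ and filtered colimits preserve Nisnevich excision. So $L_{\mathrm{mot}}h^{\mathrm{pre}}\to E$ factors through $\Phi^\infty h\to\Phi^\infty E\simeq E$, and $\lambda$ comes from some $\Phi^{n-1}h$. Finally, descent for finite closed covers gives
$$(\Phi^{n-1}h)_t(Q_{1,X},\Delta_{1,X})\simeq h_t(Q_{n,X},\Delta_{n,X})[n-1].\qquad∎$$

### 5.5. Killing the class on a modification

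Let $P$ be an integral separated $S$-scheme of finite type on which $t\neq0$. Let $D\subset P$ be an effective Cartier divisor with ideal $J$.

Consider pairs $(Y,N)$, where $N\ge1$ and $Y\to P$ is a modification on which $(J,t^N)\mathcal O_Y$ is invertible. Let $D_{Y,N}\subset Y$ be defined by the ideal $J\mathcal O_Y\cdot((J,t^N)\mathcal O_Y)^{-1}$. If $Y'$ dominates $Y$ and $N'\ge N$, then $D_{Y',N'}$ maps into $D_{Y,N}$. So the pairs $(Y,D_{Y,N})$ form a cofiltered system over $(P,D)$.

**Lemma 5.5.** *For every Thom sheaf $h$, one has $\operatorname{colim}_{Y,N}h_t(Y,D_{Y,N})=0$.*

*Proof.* We show that the colimits of $h_t(Y)$ and of $h_t(D_{Y,N})$ both vanish. Each term is the spectrum of global sections of a Nisnevich sheaf on $Y$.

The Nisnevich cohomological dimension of every $Y$ is at most $\dim P$. Cohomology commutes with cofiltered limits of coherent topoi (SGA 4, VI, §8.7). By the descent spectral sequences, it therefore suffices to check vanishing at the points of the limit topos.

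For a compatible system of points $y\in Y$, the ring $\operatorname{colim}\mathcal O_{Y,y}$ is a valuation ring of the function field of $P$. The local ring $V$ at a point of the limit topos is henselian and ind-étale over such a ring. So $V$ is a henselian valuation ring in which $t\ne0$.

The first stalk is $h_t(V)$, which vanishes by (5.3). For the second, write $JV=(s)$. The stalk is $h_t(V')$, where
$$V'=\operatorname{colim}_NV/(s:t^N).$$
Either $V'=0$, or $t$ is a nonzerodivisor in the nonzero ring $V'$. In the second case $V'_{\mathrm{red}}$ is a henselian valuation ring in which $t\neq0$. Since cdh sheaves are insensitive to nilpotents, (5.3) applies again. ∎

### 5.6. Proof of Proposition 5.2

We first record a regularity statement. Let $Q$ be a model that is smooth over $\mathbb Z$, and suppose that $V(t)\subset Q$ is supported on a relative strict normal crossings divisor. We claim that $Q_X$ is regular and integral.

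The scheme $Q_X$ is defined in $X\times_{\mathbb Z}Q$ by $t_X-t_Q=0$. At a point where $t=0$, let $x_1,\dots,x_l$ define the components of $V(t_Q)$ through that point. Then $t_X,x_1,\dots,x_l$ is part of a regular system of parameters, since it cuts out a scheme smooth over $Z$. As $t_Q$ is a unit times a nonconstant monomial in the $x_i$, the same holds for $t_X-t_Q,x_1,\dots,x_l$. So $Q_X$ is regular and $X[1/t]\times\mathbb A^n$ is dense in it. This proves the claim.

By Lemma 5.3, it suffices to show that every $\lambda\in\pi_*E_t(Q_{1,X},\Delta_{1,X})$ is zero. The $\mathbb P^1$-suspension in Lemma 5.4 is split injective. So we may regard $\lambda$ as a class in $E_t(P,D)$ that comes from a Thom sheaf, where $(P,D)=(Q_{n,X},\Delta_{n,X})$. By Lemma 5.5, it vanishes in $E_t(Y,D_{Y,N})$ for some $(Y,N)$.

Let $I$ be the ideal of $\Delta_n$ in $Q_n$. The ideal $(I,t^N)$ is monomial with respect to the relative normal crossings divisor $\Delta_n\cup V(t)$. It becomes invertible after a sequence $Q'\to Q_n$ of blow-ups of strata lying over $t=0$ [Go]. Let $D'\subset Q'$ be defined by $I\mathcal O_{Q'}\cdot((I,t^N)\mathcal O_{Q'})^{-1}$. Then $(Q',D')\to(Q_n,\Delta_n)$ is a morphism of models, and $Q'_X$ is regular by the claim.

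Enlarge $Y$ so that it dominates $Q'_X$. Then $D_{Y,N}$ is exactly the inverse image of $D'_X$. Consider
$$E_t(P,D)\longrightarrow E_t(Q'_X,D'_X)\longrightarrow E_t(Y,D_{Y,N}).$$
The first map has a retraction by Lemma 5.3. For the second, tensor the retraction of Lemma 5.1 with $a_!\mathbf 1(q)[2q]$, where $a$ is the inclusion of $Q'_X\setminus D'_X$. By the projection formula, the second map also has a retraction.

The composite is therefore injective on homotopy groups. It kills $\lambda$, so $\lambda=0$. ∎

## 6. Motivic cohomology and higher cycles

*Proof of Theorem D for $\mathrm H\mathbb Z$.* The functors $i^*$ and $i^!$ commute with colimits and Tate twists. So purity for $\mathrm{MGL}$ implies purity for $\mathrm{MGL}/(a_1,a_2,\dots)$, where the $a_i$ are generators of the Lazard ring. It remains to use the Hopkins–Morel equivalence
$$\mathrm{MGL}/(a_1,a_2,\dots)\simeq\mathrm H\mathbb Z\quad\text{over }\mathbb Z,$$
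which was recently proved by Bachmann and Hopkins [BH].

That equivalence also follows from Section 5, as follows. Let $C$ be the cone of the comparison map. It vanishes over $\mathbb Q$ by [Ho]. Take $X=\operatorname{Spec}\mathbb Z_{(p)}$ and $t=p$. Purity for $\mathrm H\mathbb Z$ is known for this pair [Sp; Ta, Thm. 4.16], so it holds for $C$.

By (5.1), $i^!(C\otimes L)=0$. Since $C\otimes L$ is supported at the closed point, it is zero. But $i^*L$ contains $\mathbf 1$ as a summand, because the Euler class of a trivial line bundle vanishes. Thus $i^*C=0$ for every $p$, and $C=0$ by (F1). ∎

*Proof of Theorem E.* Assume $X$ is connected, and let $f:X\to\operatorname{Spec}\mathbb Z$ have virtual relative dimension $e$. Embed $X$ as a closed subscheme of a smooth $\mathbb Z$-scheme. Theorem D and smooth purity give
$$\mathrm H\mathbb Z_X(e)[2e]\simeq f^!\mathrm H\mathbb Z.$$
The right side represents the Bloch–Levine higher Chow groups, defined as Zariski hyperhomology of the cycle complex [Ta, Thm. 1.1(5)]. This gives the stated isomorphism. Products and pullbacks come from the commutative ring spectrum $\mathrm H\mathbb Z$.

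Let $\mathcal D\in\mathrm{SH}(\mathbb Q)$ be the commutative $\mathrm H\mathbb Z$-algebra representing real Deligne–Beilinson cohomology. Its structure map is the Beilinson regulator; see [HS], and [BNT] for the coherent multiplicative structure. Let $\eta:X_{\mathbb Q}\to X$ be the inclusion, and put
$$\widehat{\mathrm H}_X=\operatorname{fib}(\mathrm H\mathbb Z_X\to\eta_*\mathcal D_{X_{\mathbb Q}}),\qquad \widehat{\mathrm{CH}}{}^p(X,n)^0=\widehat{\mathrm H}_X^{\,2p-n,\,p}(X).$$
The fibre of a map of commutative algebras is a nonunital commutative algebra, and this map is natural in $X$. Its long exact sequence, combined with the isomorphism just proved, is the sequence in Theorem E. ∎
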